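# Global convergence of a thresholding algorithm to Willmore-type flows in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an explicit convolution-thresholding algorithm converges, along subsequences, for all times and in every dimension $N\ge2$, to a weak solution of the Willmore-type flow on the flat torus. No hypothesis is made on the evolution. The limit is a family of integral varifolds with square integrable second fundamental form. It satisfies the sharp energy inequality, and it solves the equation up to an error bounded by the energy defect. We prove weak-strong uniqueness for such solutions. For planar curves we show that the defect vanishes, also after self-contact.

## 1. Introduction

This paper is concerned with the convergence of thresholding to the $L^2$-gradient flow of the Willmore-type energy. Let $\mathbb T=(\mathbb R/L\mathbb Z)^N$, $N\ge2$, and $\lambda\in\mathbb R$. For a hypersurface $\Gamma=\partial\Omega\subset\mathbb T$ with outer normal $\nu$, second fundamental form $A=-\nabla\nu$, principal curvatures $\kappa_i$ and $H=\operatorname{tr}A$, set
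$$\mathcal E(\Gamma)=\int_\Gamma (Q(A)+\lambda)\,d\mathcal H^{N-1},\qquad Q(A)=\frac{H^2+2|A|^2}6=\frac12H^2-\frac23\sum_{i<j}\kappa_i\kappa_j .$$
The gradient flow moves $\Gamma$ with outer normal velocity
$$V=-\Big(\Delta_\Gamma H+H|A|^2-\frac12H^3+2\sum_{i<j<l}\kappa_i\kappa_j\kappa_l-\lambda H\Big).\tag{1.1}$$
This is the elastic flow for $N=2$, and the Willmore flow for $N=3$, $\lambda=0$.

For smooth solutions see Simonett [24] and Kuwert–Schätzle [16], and for weak parametric solutions of small energy see Palmurella–Rivière [23]. The flow has no comparison principle and can lose embeddedness (Blatt [5]). Phase-field and finite element approximations converge while a smooth solution exists (Fei–Liu [9], Kovács–Li–Lubich [15]).

Thresholding was introduced for mean curvature flow by Merriman–Bence–Osher [20]. Esedoḡlu–Otto [7] found its minimizing movement structure. Laux–Otto [17] used this structure to prove convergence to a weak solution, assuming that the energies converge. For the Willmore flow, algorithms were proposed by Grzhibovskis–Heintz [11] and Esedoḡlu–Ruuth–Tsai [8], and for (1.1) in all dimensions by Ishii–Kohsaka–Miyake–Sakakibara [14]. These works analyze a single step from a smooth set. The authors of [14] point out that no convergence theorem is known. They raise the problem of constructing a suitable solution and proving convergence to it by gradient flow methods.

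Our purpose is to solve this problem for the following algorithm. Let
$$G(z)=c_N(1+|z|^2)^{-(N+5)/2},\qquad \int G=1,\qquad G_r(z)=r^{-N}G(z/r).$$
Given a time step $h>0$, put
$$\varepsilon=2h^{1/4},\qquad K^0=2G_\varepsilon-G_{2\varepsilon},\qquad K=K^0+\tfrac34\lambda\varepsilon^2G_\varepsilon,\qquad m=1+\tfrac34\lambda\varepsilon^2 .$$
Starting from a set $\Omega_0$ with $C^2$ boundary, define
$$\Omega_{k+1}=\{x\in\mathbb T\mid K*\chi_{\Omega_k}(x)\ge m/2\}.\tag{1.2}$$
We obtain three results.

* In every dimension, (1.2) converges along subsequences, for all times, to a weak solution of (1.1) (Theorem 4.2).
* Every weak solution agrees with the smooth one as long as the latter exists and is embedded (Theorem 5.1).
* For $N=2$ the energies converge at almost every time, and the limit solves the weak equation exactly (Theorem 6.1).

The use of two scales comes from [11, 8], and two choices make the proof possible. With scale ratio $2$, the energy of the algorithm measures the segments whose endpoints lie in one phase and whose midpoint lies in the other. It is therefore nonnegative, although $K$ changes sign. This is the triangle inequality behind the monotonicity lemma of [7]. Secondly, the algebraic decay of $G$ lets the energy control the stress. We make no assertion about the Gauss kernel or the kernel of [14]. For $N\ge3$ we do not show that the defect vanishes beyond the smooth regime.

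Bending energies arise from nonlocal perimeters also in Angiuli–Massari–Miranda [3] and Muratov–Novaga–Simon [22]. Our blow-up measures follow the idea of Alberti–Müller [1]. The use of a defect, and the relative energy method, are modelled on [6, 10, 12].

Section 2 collects preliminaries. Section 3 studies the energy as $\varepsilon\to0$. Section 4 proves convergence, Section 5 proves weak-strong uniqueness, and Section 6 treats planar curves. Two proofs are deferred to the appendices.

## 2. Preliminaries

We write $n=N-1$, $\mathbb S$ for the unit sphere, and $\Pi=I-\nu\otimes\nu$. Functions on $\mathbb T$ are identified with periodic functions, and $\chi$ always denotes an indicator function. We assume $\frac34|\lambda|\varepsilon^2\le\frac12$, and put
$$u=G_\varepsilon*\chi,\qquad U=K*\chi .$$

### 2.1. The kernel and the energy

The kernel $G$ is a Student density. It is a scale mixture of Gaussians, and $\widehat G(\xi)=(1+|\xi|+|\xi|^2/3)e^{-|\xi|}$. We have $|D^jG|\le C_jG$, $|z||\nabla G|\le CG$ and $G_2\le CG$. The one-dimensional marginals of $G$ and $2G-G_2$ are
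$$g(s)=\frac8{3\pi}(1+s^2)^{-3},\qquad q(s)=2g(s)-\tfrac12g(s/2).$$
With $\Theta(s)=\int_{-\infty}^sg$, one computes
$$q(0)=\frac4\pi,\qquad \int|s|g=\int|s|^3g=\frac4{3\pi},\qquad \Theta(1)>0.9,\qquad g(1)>0.1 .$$
If $A$ is symmetric, $A\nu=0$ and $A'$ is any matrix, the Gaussian fourth moments give
$$\pi\int_{\nu^\perp}A(z,z)A'(z,z)\,G(z)\,d\mathcal H^n(z)=\tfrac13(H\Pi+2A):A'.\tag{2.1}$$

The energy of the algorithm is
$$E_\varepsilon(\chi)=\frac{2\pi}{\varepsilon^3}\int_{\mathbb T}(1-\chi)K*\chi=B_\varepsilon(\chi)+\lambda P_\varepsilon(\chi),\qquad P_\varepsilon(\chi)=\frac{3\pi}{2\varepsilon}\int_{\mathbb T}(1-\chi)u .$$
For $f$ with values in $[0,1]$, write $f_0=f(x)$, $f_\pm=f(x\pm z)$, and set
$$\tau_f(x,z)=f_0(1-f_+)(1-f_-)+(1-f_0)f_+f_-=f_0-f_0f_+-f_0f_-+f_+f_- .$$
For indicator functions,
$$2\tau_\chi=|\chi_+-\chi_0|+|\chi_0-\chi_-|-|\chi_+-\chi_-|.\tag{2.2}$$

**Lemma 2.1.** *$B_\varepsilon(\chi)$ is the total mass of the nonnegative measure*
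$$\beta_\varepsilon=2\pi\varepsilon^{-3}\,\tau_\chi(x,\varepsilon z)\,G(z)\,dx\,dz\quad\text{on }\mathbb T\times\mathbb R^N .$$
*Moreover, $\omega(z)=\int_{\mathbb T}|\chi(x+z)-\chi(x)|dx$ satisfies*
$$\omega(\varepsilon z)\le C(1+|z|)\int_{B_1}\omega(\varepsilon y)\,dy\le C(1+|z|)\,\varepsilon P_\varepsilon,\qquad \int_{\mathbb T}u(1-u)\le C\varepsilon P_\varepsilon .\tag{2.3}$$

**Proof.** We have $\int(1-\chi)G_r*\chi=\frac12\int G(z)\omega(rz)dz$, so the first claim follows from (2.2). The function $\omega$ is subadditive. For $|z|\le\frac12$, average $\omega(\varepsilon z)\le\omega(\varepsilon y)+\omega(\varepsilon(z-y))$ over $y\in B_{1/2}$. For larger $z$, subdivide. Finally, $\int u(1-u)=\frac12\iint G(y)G(y')\omega(\varepsilon(y-y'))$. ∎

### 2.2. Half-spaces

Let $\mathcal X=\{f\in L^\infty(\mathbb R^N)\mid0\le f\le1\}$ with the weak* topology. It is compact and metrizable, and convergence in $\mathcal X$ implies locally smooth convergence of $G*f$. Let $\iota_{\nu,s}$ be the indicator of $\{y\cdot\nu<s\}$, so that $G*\iota_{\nu,s}(y)=\Theta(s-y\cdot\nu)$. Let $\mathcal I$ consist of all $\iota_{\nu,s}$ and the constants $0,1$. Define
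$$e(f)=\iint(1+|y|)^{-N-1}G(z)\tau_f(y,z)\,dy\,dz,\qquad \chi^x(y)=\chi(x+\varepsilon y).$$
Then
$$\int_{\mathbb T}e(\chi^x)\,dx=C\varepsilon^3B_\varepsilon(\chi),\qquad e(\chi^x)\le Ce(\chi^{x'})\ \text{ if }|x-x'|\le\varepsilon.\tag{2.4}$$
The following rigidity theorem is proved in Appendix A.

**Theorem 2.2.**

(i) *The function $e$ is continuous on $\mathcal X$ and vanishes exactly on $\mathcal I$.*

(ii) *If $\int_{B_{R+1}}f\le|B_1|/4$, then $\int_{B_R}f\le C_R\,e(f)$. The same holds for $1-f$.*

(iii) *If $f$ is an indicator function and $G*f(0)\in[\frac14,\frac34]$, there are $\nu$ and $|s|\le1$ with $\int G|f-\iota_{\nu,s}|\le C\sqrt{e(f)}$.*

In case (iii), each derivative of $G*f$ and $G_2*f$ at $0$ is within $C\sqrt{e(f)}$ of its value for $\iota_{\nu,s}$.

### 2.3. Curvature varifolds

An oriented integral varifold is a finite measure on $\mathbb T\times\mathbb S$ of the form
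$$\mu=\mathcal H^n\llcorner\Sigma\otimes(\theta_+\delta_{\nu(x)}+\theta_-\delta_{-\nu(x)}),$$
where $\Sigma$ is rectifiable with normal $\nu(x)$, and $\theta_\pm(x)$ are nonnegative integers. We call $\mu$ a *curvature varifold* if there is a symmetric matrix field $A\in L^2(\mu)$ with $A\nu=0$ and
$$\int\big(\Pi\nabla_xF-A\nabla_\nu F+H\nu F\big)\,d\mu=0\qquad\text{for all }F\in C^1(\mathbb T\times\mathbb S),\tag{2.5}$$
where $H=\operatorname{tr}A$ (cf. [13, 4]). We use three known facts.

* **(V1)** Oriented integral varifolds with bounded mass, first variation and boundary mass form a compact class [13, Theorem 3.1].
* **(V2)** Suppose an integral varifold satisfies the unoriented form of (2.5), with test functions $F(x,\Pi)$, up to a Radon measure acting on $F$. Then $\Pi$ is approximately differentiable almost everywhere, and its approximate gradient is the curvature coefficient, here $A_{ij}\nu_l+A_{il}\nu_j$ [18].
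* **(V3)** A rectifiable $n$-varifold $W$ in $\mathbb R^N$ satisfies $\|W\|\{\text{density}\ge1\}\le C\|W\|(\mathbb R^N)^{1/n}\|\delta W\|(\mathbb R^N)$; see [2, Theorem 7.1] and [19, Theorem 2.2]. By a cutoff, this holds on $\mathbb T$ with $\|\delta W\|+\|W\|$ in place of $\|\delta W\|$.

**Lemma 2.3.** *For a curvature varifold, $A$ is determined by $\mu$, and $A\otimes\nu$ is $\mu$-a.e. a function of $x$ alone. Let $Y(x,z)$ be a smooth vector field which either has compact support or equals $G(z)$ times a quadratic form in $z$. Then*
$$\iint\operatorname{sgn}(z\cdot\nu)\big[\nu\cdot(z\cdot\nabla_x)Y-(z\cdot\nu)\operatorname{div}_xY\big]dz\,d\mu=2\iint_{\nu^\perp}(Y\cdot\nu)A(z,z)\,d\mathcal H^nd\mu.\tag{2.6}$$

**Proof.** Fix $\nu_0\in\mathbb S$. For a.e. $c\in(0,1)$, the quantity $\delta^{-1}\int_{\{c<\nu\cdot\nu_0<c+\delta\}}|A|d\mu$ stays bounded as $\delta\to0$. Multiplying $F$ by cutoffs in $\nu\cdot\nu_0$ shows that (V2) applies to $\mu\llcorner\{\nu\cdot\nu_0>c\}$. The approximate gradient of $\Pi$ on $\Sigma$ does not depend on the orientation, which proves the first claim.

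Put $F_{ij}=\int z_iY_j\operatorname{sgn}(z\cdot\nu)dz$. Then $\partial_{\nu_l}F_{ij}=2\int_{\nu^\perp}z_iz_lY_j$. Apply the $i$-th component of (2.5) to $\nu_jF_{ij}$ and the $j$-th to $\nu_iF_{ij}$, and subtract. Summing over indices gives
$$\int(\nu_j\partial_{x_i}-\nu_i\partial_{x_j})F_{ij}\,d\mu=\int(\nu_jA_{il}-\nu_iA_{jl})\partial_{\nu_l}F_{ij}\,d\mu,$$
which is (2.6). ∎

We set $\mathcal E(\mu)=\int(Q(A)+\lambda)d\mu$. For a vector field $X$, with $(\nu\cdot D^2X)_{ij}=\nu\cdot\partial_i\partial_jX$, we set
$$\delta\mathcal E(\mu)X=\int\Big[\tfrac13(H\Pi+2A):(\nu\cdot D^2X-2A\,DX)+Q(A)(\operatorname{div}X+\nu\cdot DX\nu)+\lambda\Pi:DX\Big]d\mu.\tag{2.7}$$
For a smooth hypersurface this is the first variation of $\mathcal E$. Indeed, along $X$ the metric varies by the tangential part of $DX+DX^T$, and the second fundamental form by that of $\nu\cdot D^2X+(\nu\cdot DX\nu)A$.

## 3. Asymptotic behavior of the nonlocal energy

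### 3.1. The limit varifold

Fix $0\le\gamma\in C_c^\infty(\frac14,\frac34)$ with $\int\gamma=1$ and $\gamma(\frac12)>0$. Fix a smooth $\eta$ with values in $[0,1]$, equal to $0$ on $[0,\frac1{40}]$ and to $1$ on $[\frac1{20},\infty)$. For smooth $F(x,\nu)$ define
$$J_F(\chi)=\frac1\varepsilon\int_{\mathbb T}j_F(x,u,\varepsilon\nabla u)\,dx,\qquad j_F(x,u,p)=\gamma(u)\eta(|p|)\,|p|\,F\Big(x,-\frac p{|p|}\Big).$$

**Lemma 3.1.** *$J_1\le CP_\varepsilon$ and $P_\varepsilon\le C(J_1+\varepsilon^2B_\varepsilon)$.*

**Proof.** The first bound follows from (2.3). We claim that, on $\mathcal X$,
$$\int_{B_1}f\int_{B_1}(1-f)\le C\Big(e(f)+\int_{B_3}j_1(G*f,\nabla G*f)\,dy\Big).$$
By compactness it suffices to prove this near each $f_*\in\mathcal X$. This is clear if the right side is positive at $f_*$. Otherwise $f_*\in\mathcal I$ is constant on $B_3$, and Theorem 2.2 (ii) applies. Now take $f=\chi^x$, integrate in $x$, and use (2.3) and (2.4). ∎

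For the rest of this section, $\varepsilon\to0$ and $\chi=\chi_\varepsilon$ satisfies $B_\varepsilon+P_\varepsilon\le C$. Call $\Phi\in C(\mathbb T\times\mathcal X)$ *admissible* if $|\Phi(x,f)|\le Ce(f)$ for $f$ near $0$ and near $1$. Such a $\Phi$ is bounded by a multiple of $e(f)+G*f(0)(1-G*f(0))$.

**Proposition 3.2.** *There are a subsequence and a finite measure $\mu$ on $\mathbb T\times\mathbb S$ such that, for all admissible $\Phi$,*
$$\frac1\varepsilon\int_{\mathbb T}\Phi(x,\chi^x)\,dx\to\iint_{\mathbb R}\Phi(x,\iota_{\nu,s})\,ds\,d\mu(x,\nu).\tag{3.1}$$
*In particular $J_F(\chi_\varepsilon)\to\int F\,d\mu$.*

**Proof.** Push $\varepsilon^{-1}dx$ forward by $x\mapsto(x,\chi^x)$. By (2.3), these measures are bounded on compact subsets of $\mathbb T\times(\mathcal X\setminus\{0,1\})$. Take a limit. By (2.4) it is carried by $\{e=0\}$, so it is a measure in $(x,\nu,s)$.

Since $\chi^{x+\varepsilon y}=\chi^x(\cdot+y)$, the limit is invariant under $s\mapsto s-y\cdot\nu$ for every $y$. Hence it equals $\mu\otimes ds$. Finally, an admissible $\Phi$ is the sum of a compactly supported function and a function bounded by $Ce$. The latter contributes $O(\varepsilon^2)$. ∎

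We keep this subsequence. Put
$$d_r(y,z)=|\chi(y+rz/2)-\chi(y-rz/2)|.$$
For $\rho\in(0,1)$, let $S=S_\rho$ be a smooth nondecreasing function, equal to $0$ below $\Theta(-\rho)$ and to $1$ above $\Theta(\rho)$.

**Proposition 3.3.**

(i) *If $\theta(y,z)$ is continuous and $|\theta|\le C(1+|z|^2)G$, then $\varepsilon^{-1}\iint\theta\, d_\varepsilon\,dy\,dz\to\iint\theta\,|z\cdot\nu|\,dz\,d\mu$. In particular $P_\varepsilon\to\mu(\mathbb T\times\mathbb S)$.*

(ii) *We have $\limsup\varepsilon^{-1}\|\chi-S(u)\|_{L^1}\le C\rho$. The sequence $\chi_\varepsilon$ is precompact in $L^1$, and every limit $\chi$ satisfies $\int\chi\operatorname{div}X=\int X\cdot\nu\,d\mu$.*

(iii) *$\mu$ is a curvature varifold.*

**Proof.** Let $\alpha$ be a compactly supported mollifier.

*Step 1.* For compactly supported $\theta$, apply (3.1) to
$$\Phi(x,f)=\iint\alpha(y)\theta(x,z)\big[f(y+\tfrac z2)+f(y-\tfrac z2)-2f(y+\tfrac z2)f(y-\tfrac z2)\big]dy\,dz .$$
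It is admissible by Theorem 2.2 (ii). For general $\theta$, the tails are controlled by (2.3), since $|z|^3G\in L^1$. This proves (i).

*Step 2.* The functional $\int\alpha\,[f(1-S(G*f))+(1-f)S(G*f)]\,dy$ is admissible for the same reason. It gives the first claim in (ii). By (2.3), $S(u)$ is bounded in $BV$. By (3.1), $-\int X\cdot\nabla S(u)\to\int X\cdot\nu\,d\mu$.

*Step 3.* Let $\Sigma_\varepsilon=\{u=\frac12,\ \varepsilon|\nabla u|>\frac1{40}\}$, oriented by $-\nabla u$. Since $|D^2u|\le C\varepsilon^{-2}$, its area in each ball of radius $\varepsilon$ is at most $C\varepsilon^n$. Thus (2.4) gives
$$\int_{\Sigma_\varepsilon}e(\chi^x)\,d\mathcal H^n\le C\varepsilon^2 .$$
By Theorem 2.2 (iii), the second fundamental form of $\Sigma_\varepsilon$ is at most $C\sqrt{e(\chi^x)}/\varepsilon$, and so is bounded in $L^2$. By the same theorem, $e(\chi^x)\ge c$ on the part where $\varepsilon|\nabla u|<\frac1{20}$. This part therefore has area $O(\varepsilon^2)$. The coarea formula gives a regular value $r\in(\frac1{40},\frac1{20})$ such that $\Sigma'_\varepsilon=\Sigma_\varepsilon\cap\{\varepsilon|\nabla u|\ge r\}$ has $\mathcal H^{n-1}(\partial\Sigma'_\varepsilon)\le C\varepsilon$.

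The functional
$$\Phi(x,f)=\int_{\{G*f=1/2\}}\alpha\;\eta(|\nabla G*f|)\,F\Big(x,-\frac{\nabla G*f}{|\nabla G*f|}\Big)d\mathcal H^n$$
is continuous by the implicit function theorem, and it vanishes near $0$ and $1$. So (3.1) shows that $\Sigma_\varepsilon'\to\mu$ as oriented varifolds. By (V1), $\mu$ is integral. The identity (2.5) holds on $\Sigma'_\varepsilon$ up to $O(\varepsilon)$. It is linear in the second fundamental form, so it passes to the weak limit. ∎

### 3.2. Lower bound and first variation

Define a measure on $\mathbb T\times\mathbb R^N$ by
$$\int\varphi\,d\beta_\mu=\frac\pi2\iint_{\nu^\perp}\varphi(x,z)A(z,z)^2G(z)\,d\mathcal H^n(z)\,d\mu .$$
By (2.1), its $x$-marginal is that of $Q(A)\mu$.

**Theorem 3.4.** *For bounded continuous $\varphi\ge0$, we have $\liminf\int\varphi\,d\beta_\varepsilon\ge\int\varphi\,d\beta_\mu$.*

**Proof.** Let $\varphi\ge0$ and a vector field $b(x,z)$ be smooth with compact support. Let $\tau^b$ be half the right side of (2.2), evaluated at the three points $x+\varepsilon z$, $x+\varepsilon^2b$, $x-\varepsilon z$. Then $\tau^0=\tau_\chi(x,\varepsilon z)$, and $\tau^b\ge0$ by the triangle inequality.

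Let $\varphi^b_\varepsilon$ be the density of the push-forward of $\varphi\,dx\,dz$ under the diffeomorphism
$$(x,z)\mapsto(x+\tfrac\varepsilon2z+\tfrac{\varepsilon^2}2b,\ z-\varepsilon b).$$
Parametrizing each pair of points by its midpoint and its difference, we find
$$2\iint\varphi(\tau^b-\tau^0)=\iint(\varphi^b_\varepsilon+\varphi^b_{-\varepsilon}-\varphi^0_\varepsilon-\varphi^0_{-\varepsilon})\,d_\varepsilon=\varepsilon^2\iint(\theta+o(1))\,d_\varepsilon .$$
Here the error is uniform with bounded support, and
$$\theta=\partial_\varepsilon^2(\varphi_\varepsilon^b-\varphi^0_\varepsilon)\big|_{\varepsilon=0}=-\operatorname{div}_x(\varphi b)-\partial_{x_i}\partial_{z_j}(\varphi z_ib_j)+\partial_{z_i}\partial_{z_j}(\varphi b_ib_j).$$
Apply Proposition 3.3 (i), integrate by parts in $z$, and use (2.6) with $Y=\varphi b$. This gives
$$\varepsilon^{-3}\iint\varphi(\tau^b-\tau^0)\to\iint_{\nu^\perp}\varphi\,\big[(b\cdot\nu)A(z,z)+(b\cdot\nu)^2\big]d\mathcal H^nd\mu .$$
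By Lemma 2.3, $-\frac12A(z,z)\nu$ is a function of $(x,z)$. We may therefore let $b$ tend to it in $L^2(\varphi\,d\mathcal H^nd\mu)$. Since $\tau^b\ge0$, we obtain
$$\liminf\varepsilon^{-3}\iint\varphi\,\tau^0\ge\frac14\iint_{\nu^\perp}\varphi\,A(z,z)^2\,d\mathcal H^nd\mu.$$
Approximation from below completes the proof. ∎

Let $\delta E_\varepsilon(\chi)X$ denote the derivative of $E_\varepsilon$ when $\chi$ is transported by the flow of $X$. Introduce the *bounded* matrix
$$M(z)=2I-(N+5)\frac{z\otimes z}{1+|z|^2}.$$

**Theorem 3.5.** *For smooth $X$, we have $|\delta E_\varepsilon(\chi)X|\le C_X(B_\varepsilon+P_\varepsilon)$ and*
$$\delta E_\varepsilon(\chi_\varepsilon)X-\int M:DX\,d\beta_\varepsilon\ \to\ \delta\mathcal E(\mu)X-\int M:DX\,d\beta_\mu .$$

**Proof.** *Step 1.* Put
$$a_r(y,z)=\nabla G(z)\cdot\frac{X(y+\frac r2z)-X(y-\frac r2z)}r+G(z)\big[\operatorname{div}X(y+\tfrac r2z)+\operatorname{div}X(y-\tfrac r2z)\big],$$
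so that $a_0=G\,M:DX$. A change of variables shows that the derivative of $\iint G\,d_r$ along $X$ is $\iint a_rd_r$. Hence
$$\delta P_\varepsilon X=\frac{3\pi}{4\varepsilon}\iint a_\varepsilon d_\varepsilon\to\frac{3\pi}4\iint a_0|z\cdot\nu|\,dz\,d\mu=\int\Pi:DX\,d\mu .$$
Similarly $\delta B_\varepsilon X=\pi\varepsilon^{-3}\iint(2a_\varepsilon d_\varepsilon-a_{2\varepsilon}d_{2\varepsilon})$. Eliminating $d_{2\varepsilon}$ by (2.2), we get
$$\delta B_\varepsilon X=\int\frac{a_{2\varepsilon}}G\,d\beta_\varepsilon+\frac\pi{\varepsilon^3}\iint\big[2a_\varepsilon(y,z)-a_{2\varepsilon}(y-\tfrac\varepsilon2z,z)-a_{2\varepsilon}(y+\tfrac\varepsilon2z,z)\big]d_\varepsilon.\tag{3.2}$$
We have $|a_{2\varepsilon}-a_0|\le CG\min(1,\varepsilon|z|)$, and $\beta_\varepsilon\{\varepsilon|z|>\rho\}\le C\varepsilon^2\rho^{-5}$. So the first term is $\int M:DX\,d\beta_\varepsilon+o(1)$.

*Step 2.* Write $\partial=z\cdot\nabla_y$. By Taylor's formula, the bracket in (3.2), divided by $\varepsilon^2$, is bounded by $C|z|^2G$. With (2.3), this gives the stated bound. The same quotient converges locally uniformly to
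$$-\tfrac12\nabla G\cdot\partial^3X-2G\,\partial^2\operatorname{div}X.$$
By Proposition 3.3 (i) and an integration by parts in $z$, the second term of (3.2) tends to
$$\frac\pi2\iint G\operatorname{sgn}(z\cdot\nu)\big[\nu\cdot\partial^3X-(z\cdot\nu)\partial^2\operatorname{div}X\big]dz\,d\mu=\int\tfrac13(H\Pi+2A):(\nu\cdot D^2X)\,d\mu .$$
The equality follows from (2.6) with $Y=G\,\partial^2X$, and (2.1). Finally, integration by parts in $\nu^\perp$ and (2.1) give
$$\int M:DX\,d\beta_\mu=\int\Big[Q(A)(\operatorname{div}X+\nu\cdot DX\nu)-\tfrac23(H\Pi+2A):(A\,DX)\Big]d\mu .$$
Comparison with (2.7) proves the theorem. ∎

The next lemma is proved in Appendix B.

**Lemma 3.6.** *If $\partial\Omega_0$ is of class $C^2$, then $E_\varepsilon(\chi_{\Omega_0})\to\mathcal E(\partial\Omega_0)$, $P_\varepsilon(\chi_{\Omega_0})\to\mathcal H^n(\partial\Omega_0)$ and $J_F(\chi_{\Omega_0})\to\int_{\partial\Omega_0}F(x,\nu)\,d\mathcal H^n$.*

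## 4. Convergence of the thresholding algorithm

### 4.1. Weak solutions and the main theorem

**Definition 4.1.** A *weak solution* of (1.1) starting from $\Omega_0$ consists of indicator functions $\chi_t$ and curvature varifolds $\mu_t$ for $t\ge0$, a function $V$ in $L^2(d\mu_t\,dt)$ on bounded time intervals, and a measurable family of nonnegative measures $\mathfrak d_t$ on $\mathbb T$, with the following properties.

**(W1)** The map $t\mapsto\chi_t$ is continuous in $L^1$, and $t\mapsto\mu_t$ is weakly continuous. They start from $\chi_{\Omega_0}$ and the varifold of $\partial\Omega_0$. For all $t$ and smooth $X$, $\int\chi_t\operatorname{div}X=\int X\cdot\nu\,d\mu_t$.

**(W2)** For all $T$ and $\zeta\in C_c^\infty((0,T)\times\mathbb T)$,
$$\iint\chi_t\,\partial_t\zeta\,dx\,dt+\iint V\zeta\,d\mu_t\,dt=0,\qquad\Big|\iint(\partial_t\zeta+V\nu\cdot\nabla\zeta)\,d\mu_t\,dt\Big|\le C_T\sup|\zeta| .$$

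**(W3)** For all $X\in C_c^\infty((0,\infty)\times\mathbb T;\mathbb R^N)$, with $C_N=\sup|M|$,
$$\Big|\iint V\,X\cdot\nu\,d\mu_t\,dt+\int\delta\mathcal E(\mu_t)X\,dt\Big|\le C_N\iint|DX|\,d\mathfrak d_t\,dt .$$

**(W4)** Put $E(t)=\mathcal E(\mu_t)+\mathfrak d_t(\mathbb T)$ and $E(0)=\mathcal E(\partial\Omega_0)$. For a.e. $t_1<t_2$, and for $t_1=0$ and a.e. $t_2$,
$$E(t_2)+\int_{t_1}^{t_2}\!\!\int V^2d\mu_t\,dt\le E(t_1).$$

The second condition in (W2) says that $V\nu$ is a generalized velocity of $\mu_t$ in the sense of Mugnai–Röger [21]. Away from the support of the defect $\mathfrak d_t\,dt$, (W3) is exactly the weak form of (1.1).

Write $\chi^k=\chi_{\Omega_k}$, and let $\chi_h(t)=\chi^k$ for $kh\le t<(k+1)h$. Define $u^k,U^k,u(t),U(t)$ accordingly.

**Theorem 4.2.** *Let $N\ge2$, $\lambda\in\mathbb R$, and let $\Omega_0\subset\mathbb T$ have $C^2$ boundary. For every sequence $h\to0$ there are a subsequence and a weak solution on $[0,\infty)$, starting from $\Omega_0$, such that*
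$$\chi_h(t)\to\chi_t\ \text{ in }L^1(\mathbb T),\qquad J_F(\chi_h(t))\to\int F\,d\mu_t\ \text{ for all smooth }F,$$
*locally uniformly in $t\ge0$. Moreover, $E_\varepsilon(\chi_h(t))\to\mathcal E(\mu_t)+\mathfrak d_t(\mathbb T)$ for a.e. $t$.*

### 4.2. Properties of evolving sets

Put $\delta\chi^k=\chi^k-\chi^{k-1}$, $\widetilde U=2U-m$, and
$$D_k=\frac{2\pi}{\varepsilon^3}\int\delta\chi^k\,K*\delta\chi^k,\qquad R_k=\frac{2\pi}{\varepsilon^3}\int\delta\chi^k\,\widetilde U^{k-1}.$$
Expanding the quadratic form as in [7] gives
$$E_\varepsilon(\chi^{k-1})-E_\varepsilon(\chi^k)=D_k+R_k.\tag{4.1}$$
By (1.2), $\chi^k$ maximizes $\int\chi\,\widetilde U^{k-1}$, so $R_k\ge0$. Also, for smooth $X$,
$$\int\chi^k\operatorname{div}(\widetilde U^{k-1}X)=\int\operatorname{div}\big((\widetilde U^{k-1})_+X\big)=0.\tag{4.2}$$
Since $\widehat G$ is radially decreasing, $\widehat K(\xi)\ge\frac12\widehat G(\varepsilon\xi)$. Plancherel's theorem therefore gives
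$$\|G_r*\delta\chi^k\|_{L^2}^2+\varepsilon^2\|\nabla G_r*\delta\chi^k\|^2_{L^2}\le C\varepsilon^3D_k\qquad(r=\varepsilon,2\varepsilon).\tag{4.3}$$

**Proposition 4.3.** *For each $T$ and all small $h$,*
$$Y_k:=B_\varepsilon(\chi^k)+P_\varepsilon(\chi^k)+\sum_{i\le k}D_i\le C_T\qquad(kh\le T).$$
*Along a subsequence, the first two convergences in Theorem 4.2 hold, (3.1) holds at every $t$ with limit $\mu_t$, and (W1) is satisfied.*

**Proof.** *Step 1.* Write $j=j_F$, $p=\varepsilon\nabla u$ and $\delta u=u^k-u^{k-1}$. Taylor's formula at $u=u^k$ and (4.3) give
$$J_F(\chi^k)-J_F(\chi^{k-1})=\int\delta u\,\Big[\frac1\varepsilon\big(j_u-j_{up}\cdot p-j_{pp}:\varepsilon^2D^2u\big)-\sum_i j_{x_ip_i}\Big]dx+O(\varepsilon^2D_k).\tag{4.4}$$
The integrand vanishes unless $u\in[\frac14,\frac34]$. The expression in round brackets vanishes for a half-space, because then $j$ is $1$-homogeneous near $p$ and $D^2u$ is a multiple of $p\otimes p$. By Theorem 2.2 (iii), this expression is $O(\sqrt{e(\chi^x)})$ in general. Using (2.3), (2.4), (4.3) and $\varepsilon^4=16h$, we obtain
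$$|J_F(\chi^k)-J_F(\chi^{k-1})|\le C_F\big(\sqrt{hD_kY_k}+\varepsilon^2D_k\big).\tag{4.5}$$
By (2.3) and (4.3), the same bound holds for the increments of $\int\zeta S(u^k)$, where $\zeta(x)$ and $S$ are fixed.

*Step 2.* By (4.1) and Lemma 3.6, $Y_k\le C+CP_\varepsilon(\chi^k)$. Lemma 3.1, (4.5) and Young's inequality now give, for small $h$,
$$Y_k\le C+\tfrac12Y_k+Ch\sum_{i\le k}Y_i .$$
Gronwall's lemma proves the bound.

*Step 3.* By Step 1, $J_F(\chi_h(t))$ and $\int\zeta S(u(t))$ change by at most $C(|t-t'|+h)^{1/2}$ between times $t,t'\le T$. Also $\|\chi_h(t)-S(u(t))\|_{L^1}\le C\varepsilon$. By Arzelà–Ascoli and a diagonal argument, $J_F(\chi_h(t))$ and $\int\zeta\chi_h(t)$ converge locally uniformly to continuous functions. These functions determine the limits in Propositions 3.2 and 3.3 at each $t$. Weak convergence of indicator functions to an indicator function is strong, so the remaining claims follow. ∎

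By uniqueness, $A\mu_t$ is the limit of the curvature measures in Proposition 3.3 at every $t$. In particular, it depends measurably on $t$.

### 4.3. The velocity

For $t\ge h$ put
$$w_h=\frac\varepsilon h\big(u(t)-u(t-h)\big),\qquad W_h=\frac\varepsilon h\big(U(t)-U(t-h)\big).$$
By (4.3) and Proposition 4.3,
$$\frac1\varepsilon\int_h^T\!\!\int\big(w_h^2+W_h^2+\varepsilon^2|\nabla w_h|^2+\varepsilon^2|\nabla W_h|^2\big)\le C_T.\tag{4.6}$$
By the Schwarz inequality, (3.1) and the Riesz theorem, there are a further subsequence and $w\in L^2(ds\,d\mu_t\,dt)$, locally in time, such that
$$\frac1\varepsilon\iint w_h\,\Phi(t,x,\chi_h(t)^x)\,dx\,dt\to\iiint w\,\Phi(t,x,\iota_{\nu,s})\,ds\,d\mu_t\,dt .$$
This holds for all $\Phi\in C_c((0,\infty)\times\mathbb T\times(\mathcal X\setminus\{0,1\}))$. Define $W$ from $W_h$ in the same way.

**Lemma 4.4.** *There is $V(t,x,\nu)$ such that $w=Vg(s)$ and $W=Vq(s)$.*

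**Proof.** Let $j(t,x,u,p,U)$ be smooth, with compact support in $t>0$ and in $u\in(0,1)$. Evaluate it at $p=\varepsilon\nabla u$. Its support in $x$ has volume $O(\varepsilon)$ by (2.3). Summation by parts in time, Taylor's formula and (4.6) give
$$\frac1\varepsilon\iint\big(j_uw_h+j_p\cdot\varepsilon\nabla w_h+j_UW_h\big)\,dx\,dt=O(\varepsilon).\tag{4.7}$$
Let $\psi(t,x,u,p)$ have such a support and vanish near $p=0$. On half-spaces, it is an arbitrary test function of $(t,x,\nu,s)$.

First take $j=\psi\cdot(|p|-g(\Theta^{-1}(u)))$. The second factor vanishes identically on half-spaces. Integrating the middle term of (4.7) by parts and passing to the limit, we get
$$\iiint w\,\Big(\frac{g'}g\psi+\partial_s\psi\Big)\,ds\,d\mu_t\,dt=0 .$$
So $V:=w/g$ does not depend on $s$.

Next take $j=\psi\cdot(U-\Xi(u))$, where $\Xi(\Theta(s))=2\Theta(s)-\Theta(s/2)$. The terms containing derivatives of $\psi$ tend to zero by (3.1) and (4.6). Hence $W=\Xi'(\Theta(s))\,w=Vq$. ∎

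**Lemma 4.5.** *Let $X(t,x,u,p)$ be a smooth vector field with compact support in $t>0$. Put $X_h=X(t,x,u,\varepsilon\nabla u)$ and $\zeta(t,x,\nu)=X(t,x,\frac12,-g(0)\nu)\cdot\nu$. Then*
$$\frac\pi4\iint\chi_h\operatorname{div}(W_hX_h)\,dx\,dt\to\iint V\zeta\,d\mu_t\,dt .$$

**Proof.** By (4.6) and Proposition 3.3 (ii), replacing $\chi_h$ by $S(u)$ changes the integral by at most $C\sqrt\rho+o(1)$. By Lemma 4.4,
$$-\iint W_hX_h\cdot\nabla S(u)\to\iiint V\,q(s)\,(X\cdot\nu)\,(S\circ\Theta)'(s)\,ds\,d\mu_t\,dt .$$
As $\rho\to0$, $(S\circ\Theta)'$ tends to the Dirac mass at $0$. Since $q(0)=4/\pi$, the claim follows. ∎

### 4.4. Proof of Theorem 4.2

*Step 1. We prove (W2).* Summation by parts and Lemma 4.4 give
$$-\iint S(u)\,\partial_t\zeta=\frac1\varepsilon\iint\zeta S'(u)w_h+o(1)\to\iint V\zeta\,d\mu_t\,dt .$$
This is the first condition. For the second, sum (4.4) over $k$ with $F=\zeta(kh,x)$. The left side tends to $-\iint\partial_t\zeta\,d\mu_t\,dt$. The terms in round brackets contribute at most $C_T\sup|\zeta|$. On half-spaces, $-\sum_ij_{x_ip_i}=\gamma(u)\,\nu\cdot\nabla\zeta$. So the remaining term tends to $\iint V\nu\cdot\nabla\zeta\,d\mu_t\,dt$.

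*Step 2. We define the defect.* By (4.1) and Helly's theorem, we may assume that $E_\varepsilon(\chi_h(t))$ converges for every $t$. We may also assume that the $x$-marginals of $\beta_\varepsilon(t)$, multiplied by $dt$, converge weakly to a measure $\mathfrak b_t\,dt$. Let $\mathfrak d_t$ be $\mathfrak b_t$ minus the $x$-marginal of $Q(A)\mu_t$.

By Theorem 3.4 and Fatou's lemma, $\mathfrak d_t\ge0$. By Proposition 3.3 (i), $E_\varepsilon(\chi_h(t))\to\mathcal E(\mu_t)+\mathfrak d_t(\mathbb T)$ for a.e. $t$.

*Step 3. We prove (W3).* By (4.2),
$$\delta E_\varepsilon(\chi^k)X=-\frac{2\pi}{\varepsilon^3}\int\chi^k\operatorname{div}(\widetilde U^kX)=-\frac\pi4\int\chi^k\operatorname{div}(W_hX).\tag{4.8}$$
Lemma 4.5, Theorem 3.5 and dominated convergence yield
$$\iint VX\cdot\nu\,d\mu_t\,dt+\int\delta\mathcal E(\mu_t)X\,dt=-\lim\iint M:DX\,d(\beta_\varepsilon-\beta_{\mu_t})\,dt .$$
Apply Theorem 3.4 and Fatou's lemma to the nonnegative functions $C_N|DX|\pm M:DX$. It follows that the right side has modulus at most $C_N\iint|DX|\,d\mathfrak d_t\,dt$.

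*Step 4. We prove (W4).* Let $\zeta(t,x,\nu)$ be smooth and supported in $t_1<t<t_2$. It arises as in Lemma 4.5 from a field $X$ with compact support in $t\in(t_1,t_2)$ and $u\in(0,1)$. We claim that both $\sum D_k$ and $\sum R_k$, taken over $t_1<kh\le t_2$, have lower limit at least
$$\iint\big(V\zeta-\tfrac12\zeta^2\big)\,d\mu_t\,dt.\tag{4.9}$$
Letting $\zeta\to V$ in $L^2$, we then obtain (W4) from (4.1) and Lemma 3.6.

For the first sum, put $\varphi=-\varepsilon X_h\cdot\nabla S(u)$. Since $\widehat K\ge0$,
$$\sum D_k\ge\frac\pi{8\varepsilon}\iint\big(2W_h\varphi-\varphi\,K*\varphi\big)\,dx\,dt .$$
On half-spaces, $\varphi=(X\cdot\nu)(S\circ\Theta)'(s)$, and convolution with $K^0$ becomes convolution with $q$ in $s$. Let $h\to0$ and then $\rho\to0$. Since $\frac\pi8q(0)=\frac12$, the right side tends to (4.9).

For the second sum, let $kh\le t<(k+1)h$. Let $\tilde\chi$ be the image of $\chi^k$ under the time-$h$ flow of the fixed field $X_h(t,\cdot)$. Write $\mathcal Lf=\operatorname{div}(fX_h)$. By (2.3), $\|\mathcal L^3\widetilde U^k\|_{L^1}\le C\varepsilon^{-2}$. The maximality of $\chi^{k+1}$ and Taylor's formula give
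$$\frac{R_{k+1}}h\ge\frac{2\pi}{\varepsilon^3h}\int(\tilde\chi-\chi^k)\widetilde U^k=\frac{2\pi}{\varepsilon^3}\int\chi^k\mathcal L\widetilde U^k+\frac{\pi\varepsilon}{16}\int\chi^k\mathcal L^2\widetilde U^k+O(\varepsilon^3).$$
Integrate in $t$. By (4.8) and Lemma 4.5, the first term tends to $\iint V\zeta\,d\mu_t\,dt$.

In the second term, replace $\chi^k$ by $S(u)$. This costs at most $C\rho+o(1)$. After an integration by parts, the term becomes
$$\frac\pi{16\varepsilon}\iint\varphi\;\varepsilon\mathcal L\widetilde U\,dx\,dt.$$
On a half-space with $s=0$ we have $\widetilde U=0$ and $\varepsilon\mathcal L\widetilde U=-2q(0)\zeta+O(\varepsilon^2)$. By (3.1), the term tends to $-\frac12\iint\zeta^2d\mu_t\,dt$ as $h\to0$ and then $\rho\to0$. This proves the claim and the theorem. ∎

## 5. Weak-strong uniqueness

**Theorem 5.1.** *Let $\Gamma^*(t)=\partial\Omega^*(t)$, $0\le t\le T$, be a smooth embedded solution of (1.1). Consider any weak solution starting from $\Omega^*(0)$. For all $t\le T$, $\chi_t$ is the indicator of $\Omega^*(t)$ and $\mu_t$ is the multiplicity one varifold of $\Gamma^*(t)$. Moreover, $\mathfrak d_t=0$ for a.e. $t\le T$.*

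Let $\chi^*$ be the indicator of $\Omega^*(t)$. Let $\sigma(t,x)$ be a smooth truncation of the signed distance to $\Gamma^*(t)$, negative inside. It equals the signed distance where $|\sigma|<r_0$. Put $\xi=\nabla\sigma$, $\hat A=-D^2\sigma$ and $\varrho^2=|\nu-\xi|^2+\sigma^2$. For a pair $(\chi,\mu)$ related as in (W1), define
$$\mathcal A=\int|A-\hat A|^2d\mu,\qquad\mathcal T=\int\varrho^2d\mu,\qquad\mathcal V=\int(\chi-\chi^*)\sigma=\int|\chi-\chi^*||\sigma| .$$
The constants in the next two lemmas are uniform in $t\le T$.

**Lemma 5.2.** *Let $\mathcal G=\int F(x,\nu,A)\,d\mu+\int\chi f$, where $F$ and $f$ are smooth, and $F$ is a polynomial in $A$ of degree at most two, with quadratic part $F_2$. Suppose that $\Omega^*$ is a critical point of $\mathcal G$ among smooth sets. Then*
$$\Big|\mathcal G-\mathcal G(\Omega^*)-\int F_2(x,\nu,A-\hat A)\,d\mu\Big|\le C\big(\mathcal T+\sqrt{\mathcal A\mathcal T}+\mathcal V\big).$$

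**Proof.** We compute modulo integrands of size $O(\varrho^2+\varrho|A-\hat A|)$. Expand $F$ at $\hat A$. In the linear term, we may evaluate the coefficient at $\nu=\xi$ and cut it off near $\Gamma^*$. This coefficient then has the form $\Lambda+\xi\otimes c+c\otimes\xi$, where $\Lambda(x)$ is symmetric and $\Lambda\xi=0$.

Since $A\nu=0$, we have $A\xi=\hat A(\xi-\nu)+O(\varrho|A-\hat A|)$. By (2.5),
$$\int\Lambda:A\,d\mu=\int\big(\Pi_{il}\,\partial_l\Lambda_{ij}\,\nu_j+H\Lambda(\nu,\nu)\big)d\mu,$$
and $\Lambda(\nu,\nu)=O(\varrho^2)$. So the constant and linear terms reduce to $\int F_1(x,\nu)d\mu$, with $F_1$ smooth.

Extend $F_1$ $1$-homogeneously in $\nu$, and let $b(x)$ be a cutoff of $\nabla_\nu F_1(x,\xi)$. Then $F_1=b\cdot\nu+O(\varrho^2)$. Hence
$$\mathcal G=\int F_2(x,\nu,A-\hat A)\,d\mu+\int\chi(f+\operatorname{div}b)+O(\mathcal T+\sqrt{\mathcal A\mathcal T}).$$
For smooth perturbations of $\Omega^*$ of size $\delta$, both $\mathcal A$ and $\mathcal T$ are $O(\delta^2)$. Criticality therefore forces $f+\operatorname{div}b=0$ on $\Gamma^*$. Thus $|f+\operatorname{div}b|\le C|\sigma|$, and the lemma follows. ∎

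**Lemma 5.3.** *For each $\delta>0$ there are $c_\delta,C_\delta>0$ such that $\mathcal T\le c_\delta$ implies $\mathcal T\le\delta\mathcal A+C_\delta\mathcal V$.*

**Proof.** Let $\mathcal Z=\{\nu\cdot\xi\le\frac12\}\cup\{|\sigma|\ge r_0\}$. Take a smooth $\psi(x,\nu)\in[0,1]$, equal to $1$ on $\mathcal Z$ and to $0$ where $\varrho$ is small. The varifold $\psi\mu$ has mass at most $C\mathcal T$. By (2.5), its first variation is at most
$$C\int_{\operatorname{supp}\psi}(1+|A|)\,d\mu\le C(\mathcal T+\mathcal A).$$
Integrality and (V3) give
$$\mu(\mathcal Z)\le C\mathcal T^{1/n}(\mathcal T+\mathcal A).\tag{5.1}$$
Next, $\int\sigma^2\xi\cdot\nu\,d\mu=\int(\chi-\chi^*)\operatorname{div}(\sigma^2\xi)\le C\mathcal V$. Therefore
$$\int\sigma^2d\mu\le C(\mathcal V+\mu(\mathcal Z)).\tag{5.2}$$
Applying (2.5) to the components of $\sigma\xi$, we get
$$\int|\Pi\xi|^2d\mu=-\int\sigma\,(\Pi:D^2\sigma+H\,\xi\cdot\nu)\,d\mu .$$
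The bracket is $O(\varrho+|A-\hat A|)$. Outside $\mathcal Z$ we have $|\nu-\xi|^2\le2|\Pi\xi|^2$. Hence, for any $\delta'>0$,
$$\mathcal T\le\delta'(\mathcal T+\mathcal A)+C_{\delta'}\int\sigma^2d\mu+C\mu(\mathcal Z).$$
Inserting (5.2) and (5.1) finishes the proof. ∎

**Proof of Theorem 5.1.** *Step 1.* Extend the normal velocity $V^*$ of $\Gamma^*$ smoothly. For a constant $L_0$, put $f=V^*+L_0\sigma$ and
$$\mathcal R(t)=E(t)-\mathcal E(\Gamma^*(t))+\int(\chi_t-\chi^*)f .$$
By (1.1), $\Omega^*(t)$ is a critical point of $\mathcal E+\int\chi V^*$, and also of $\mathcal E+\int\chi f$. Since $Q(A-\hat A)\ge\frac13|A-\hat A|^2$, Lemma 5.2 gives
$$\mathcal R\ge\mathfrak d_t(\mathbb T)+\tfrac14\mathcal A-C\mathcal T+(L_0-C)\mathcal V,$$
with $C$ independent of $L_0$. By Lemma 5.3, we can fix $L_0$ and $c_0>0$ such that
$$\mathfrak d_t(\mathbb T)+\mathcal A+\mathcal T+\mathcal V\le C\mathcal R\qquad\text{whenever }\mathcal T\le c_0.\tag{5.3}$$

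*Step 2.* By criticality, $\mathcal E(\Gamma^*)+\int\chi^*f$ has time derivative $\int\chi^*\partial_tf$. So (W2) and (W4) give, for a.e. $t$,
$$\mathcal R(t)\le\int_0^t\Big[\int(Vf-V^2)\,d\mu+\int(\chi-\chi^*)\partial_tf\Big].$$
Let $X=V^*\xi$. Since $|f-X\cdot\nu|\le C\varrho$,
$$Vf-V^2=-(V-f)(V-X\cdot\nu)+(f-V)X\cdot\nu\le C\varrho^2+(f-V)X\cdot\nu .$$
Now (W3) yields $\mathcal R(t)\le\int_0^t\big(C\mathcal T+C\mathfrak d(\mathbb T)+\mathcal G\big)$, where
$$\mathcal G=\delta\mathcal E(\mu)X+\int fX\cdot\nu\,d\mu+\int(\chi-\chi^*)\partial_tf .$$

*Step 3.* Fix $t_0$. Perturb $\Omega^*(t_0)$ smoothly, with parameter $\delta$, and transport the perturbed set by the flow of $X$. This flow carries $\Omega^*(t_0)$ to $\Omega^*(t)$. Let $r(\delta,t)$ be the value of $\mathcal E+\int\chi f(t)$ on the transported set, minus its value on $\Omega^*(t)$.

By criticality, $r(0,t)=\partial_\delta r(0,t)=0$ for all $t$. Hence $\partial_tr(\delta,t_0)=O(\delta^2)$. But $\partial_tr(\delta,t_0)$ is the value of $\mathcal G$ on the perturbed set. So $\Omega^*(t_0)$ is a critical point of $\mathcal G$ with value $0$, and Lemma 5.2 gives
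$$\mathcal G\le C(\mathcal A+\mathcal T+\mathcal V).$$

*Step 4.* By (5.3), $\mathcal R(t)\le C\int_0^t\mathcal R$ on every initial interval on which $\mathcal T\le c_0$. Gronwall's lemma gives $\mathcal R=0$ a.e. there. Since $\mathcal T$ is continuous and $\mathcal T(0)=0$, this interval extends to $[0,T]$. Thus $\mathcal T=\mathcal V=0$ for all $t\le T$, and $\mathfrak d_t=0$ a.e. Finally, (W1) fixes the multiplicity. ∎

Consequently, on $[0,T]$ the whole family $\chi_h$ converges, and no subsequence is needed.

## 6. Planar curves

**Theorem 6.1.** *Let $N=2$, and consider any limit in Theorem 4.2. For every $t>0$, $\mu_t$ is given by finitely many closed $H^2$ curves without transversal crossings. Moreover, $\mathfrak d_t=0$ for a.e. $t>0$. Thus the energies converge for a.e. $t$, and for all test fields $X$,*
$$\int_0^\infty\!\!\int V\,X\cdot\nu\,d\mu_t\,dt=-\int_0^\infty\delta\mathcal E(\mu_t)X\,dt .$$

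**Proof.** Fix $t>0$. Let $k=\lfloor t/h\rfloor$ and $\Gamma=\{\widetilde U^{k-1}=0\}$, and write $e(x)=e((\chi^{k-1})^x)$.

*Step 1. We describe $\Gamma$.* Since $N=2$, (2.4) gives $\sup e\le C\varepsilon$. So every limit of blow-ups of $\chi^{k-1}$ at points of $\Gamma$ lies in $\mathcal I$. It must be some $\iota_{\nu,0}$, because $2\Theta(s)-\Theta(s/2)-\frac12$ has the sign of $s$. The blow-ups of $U^{k-1}$ converge locally smoothly.

Hence $\Gamma=\partial\Omega_k$ is smooth and embedded. For each fixed $R$ and small $h$, it is a single, almost straight arc in every ball $B_{R\varepsilon}(x)$ with $x\in\Gamma$. Its length is bounded by (2.3), and $J_F(\chi^k)-\int_\Gamma F\to0$.

Theorem 2.2 (iii) and the equation $\widetilde U^{k-1}=0$ give $\varepsilon|\kappa|+|u^{k-1}-\frac12|\le C\sqrt e$ on $\Gamma$. By (2.4),
$$\int_\Gamma\big(\kappa^2+\varepsilon^{-2}|u^{k-1}-\tfrac12|^2\big)\le C.\tag{6.1}$$
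The components of $\Gamma$ therefore have length bounded below, and their number is bounded. Along a subsequence they converge in $C^1$ and weakly in $H^2$. The limit curves represent $\mu_t$. They have no transversal crossings, since $\Gamma$ is embedded.

By Fatou's lemma, for a.e. $t$ we may take this subsequence so that also $D_k\le Ch$. We fix such a $t$. On $\Gamma$,
$$\mathsf F:=\frac{2\pi}{\varepsilon^3}(1-2K^0*\chi^k)=\frac{3\pi\lambda}\varepsilon\big(u^{k-1}-\tfrac12\big)-\frac{4\pi}{\varepsilon^3}K^0*\delta\chi^k .$$
By (6.1), (4.3) and the trace inequality at scale $\varepsilon$, $\mathsf F$ is bounded in $L^2(\Gamma)$. The energies converge along the original sequence. So it suffices to prove that $B_\varepsilon(\chi^k)\to\int Q(A)\,d\mu_t$ along the present one.

*Step 2. We localize.* Each point of the limit curves is the center of a rotated square $(-r,r)^2$ in which $\Gamma$ consists of graphs $v_1<\dots<v_\ell$, with $|v_i|\le r/2$ and $|v_i'|\le\theta$. Here $\ell$ depends only on the point, and $\theta$ can be made arbitrarily small. By Step 1, $(v_{i+1}-v_i)/\varepsilon\to\infty$ uniformly. Extend the $v_i$ to $\mathbb R$, with a common compact support, so that $v_i\rightharpoonup\bar v_i$ in $H^2$.

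For $x,z\in\mathbb R$ put
$$[v]_1=\frac{v(x+\varepsilon z)-v(x-\varepsilon z)}{2\varepsilon},\qquad[v]_2=\frac{v(x+\varepsilon z)+v(x-\varepsilon z)-2v(x)}{2\varepsilon^2}.$$
Consider the subgraph of $v$ and the increment $\varepsilon(z,z_2)$. The set of heights above $x$ at which $\tau=1$ has length $(\varepsilon^2|[v]_2|-\varepsilon|z_2-[v]_1|)_+$. So the mass of $\beta_\varepsilon$ for this subgraph is
$$b(v)=2\pi\iint\!\!\int_{-1}^1(1-|y|)\,[v]_2^2\;G\big(z,[v]_1+\varepsilon y[v]_2\big)\,dy\,dz\,dx.\tag{6.2}$$
We have
$$\|[v]_2(\cdot,z)\|_{L^2}\le\tfrac12z^2\|v''\|_{L^2},\qquad |[\psi]_1+\varepsilon y[\psi]_2|\le|z|\|\psi'\|_\infty,\qquad z^4G(z,0)\in L^1(\mathbb R).$$
Differentiating (6.2), with $G$ evaluated as there, we get for $v$ bounded in $H^2$
$$b'(v)\psi=4\pi\iiint(1-|y|)[v]_2[\psi]_2\,G+O(\|\psi'\|_\infty),\qquad|b'(v)\psi|\le C\|\psi\|_{H^2}.\tag{6.3}$$
On the other hand, $b'(v)$ is the function $2\pi\varepsilon^{-3}(1-2K^0*\chi_{\{x_2<v\}})$, evaluated on the graph.

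*Step 3. We bound the forces between the sheets.* As $|y|/\varepsilon\to\infty$, we have $K^0(y)=-(c+o(1))\varepsilon^5|y|^{-7}$ with $c>0$. In the square, write $\chi^k$ as the indicator of one side of the $i$-th graph, plus an alternating sum of indicators of the regions beyond the other graphs. Each such region lies between two cones of slope $\pm\theta$.

Let $\varsigma_i=1$ if $\Omega_k$ lies directly below the $i$-th graph, and $\varsigma_i=-1$ otherwise. On that graph, for small $\varepsilon$ and locally uniformly in $(-r,r)$, we obtain
$$\varsigma_i\mathsf F=b'(v_i)+c_1\varepsilon^2\sum_{j\ne i}(-1)^{j-i+1}\operatorname{sgn}(j-i)\frac{1+O(\theta)}{|v_j-v_i|^5}+O(\varepsilon^2),\tag{6.4}$$
where $c_1>0$.

Put $\mathsf p=\varepsilon^2\sum_i(v_{i+1}-v_i)^{-5}$. Jensen's inequality gives $\varepsilon^2\sum_i(v_{i+l}-v_i)^{-5}\le l^{-5}\mathsf p$. Multiply (6.4) by $-i$ and sum over $i$. For small $\theta$, the interaction terms add up to at least
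$$c_1\Big(1-\sum_{l\ge2}l^{-4}-C_\ell\theta\Big)\mathsf p\ge\frac{c_1}2\mathsf p .$$
Let $0\le\varphi\in C_c^\infty(-r,r)$. Testing with $\varphi$, and using (6.3) and the bound on $\mathsf F$, we get
$$\int\varphi\,\mathsf p\,dx\le C.\tag{6.5}$$

*Step 4. The energy of each sheet converges.* Test (6.4) with $\psi=\varphi(v_i-\bar v_i)$, which tends to $0$ in $C^1$. By (6.5), $b'(v_i)\psi\to0$. For fixed $z$ we have:

* $[v_i]_2\rightharpoonup\frac12z^2\bar v_i''$ weakly in $L^2$;
* $[\psi]_2-\varphi([v_i]_2-\frac12z^2\bar v_i'')\to0$ strongly in $L^2$;
* the factor $G$ tends uniformly to $G(z,z\bar v_i')$.

By (6.3) and dominated convergence in $z$, the integral (6.2) for $v_i$, with the weight $\varphi(x)$, tends to
$$\frac\pi2\iint\varphi\,z^4(\bar v_i'')^2G(z,z\bar v_i')\,dz\,dx=\frac12\int_{\operatorname{graph}\bar v_i}\varphi\,\kappa^2 .$$
Where two limit graphs coincide, their second derivatives agree a.e. So these limits add up to the integral of $\varphi\,Q(A)\,d\mu_t$ over the square.

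*Step 5. The interaction energy vanishes.* Consider triples with $\tau_{\chi^k}=1$ whose midpoint lies in $\operatorname{supp}\varphi\times(-\frac34r,\frac34r)$. Those leaving the square have $\varepsilon|z|\ge c$, and contribute $O(\varepsilon^2)$ to $\beta_\varepsilon$. Those in which a single graph separates the midpoint from both endpoints are counted in Step 4.

In every other triple, the midpoint lies between some $v_i$ and $v_{i+1}$, one endpoint lies below $v_i$, and the other lies above $v_{i+1}$. Then $\varepsilon|z|\ge c(v_{i+1}-v_i)$. By (6.5) and Hölder's inequality, such triples contribute at most
$$C\varepsilon^2\sum_i\int\varphi\,(v_{i+1}-v_i)^{-4}dx\le C\varepsilon^{2/5}.$$
Together with Theorem 3.4, this shows that the $x$-marginals of $\beta_\varepsilon$ converge to that of $Q(A)\mu_t$ near each point of the limit curves. At a fixed distance from these curves, the energy is $O(\varepsilon^2)$. Hence $B_\varepsilon(\chi^k)\to\int Q(A)\,d\mu_t$. ∎

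## Appendix A. Proof of Theorem 2.2

For a convex open set $O$, put $Z(f;O)=\iint_{\{y\pm z\in O\}}\tau_f\,dy\,dz$.

*Step 1. We prove (i).* Both $e$ and $Z(\cdot\,;B_R)$ are integrals of $f$ and $f\otimes f$ against $L^1$ kernels. So they are continuous on $\mathcal X$, and they vanish on $\mathcal I$.

Suppose $Z(f;O)=0$. Let $O_1$ be the open set of those $y\in O$ with $\int_{\{y\pm z\in O\}}f(y+z)f(y-z)dz>0$. Define $O_0$ in the same way from $1-f$. Then $f=1$ a.e. in $O_1$, and $f=0$ a.e. in $O_0$. It follows that the two sets are disjoint and midpoint convex, hence convex. Their union contains every Lebesgue point of $f$ in $O$. By the separation theorem, $f$ agrees in $O$ with an element of $\mathcal I$.

*Step 2. We prove (ii).* The hypothesis gives $\int_{B_1}(1-f(y+z))(1-f(y-z))dz\ge|B_1|/2$ for $y\in B_R$. Multiply by $f(y)$ and integrate. For the second claim, note that $\tau_{1-f}=\tau_f$.

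*Step 3.* We show that indicator functions satisfy
$$\min_{\iota\in\mathcal I}\|f-\iota\|^2_{L^1(B_r)}\le C\,Z(f;B_{8r}).\tag{A.1}$$
By scaling, take $r=1$. Suppose that (A.1) fails along a sequence of functions $f$, with $C\to\infty$. Then $Z:=Z(f;B_8)\to0$. By Step 1 we may assume that $f\to\iota\in\mathcal I$ in $L^1(B_8)$.

Let $\mathsf S$ be the open slab of points at distance less than $1$ from the boundary of $\iota$. It is empty if $\iota$ is constant. As in Step 2, $\|f-\iota\|_{L^1(B_7\setminus\mathsf S)}\le CZ$. This is a contradiction unless $\mathsf S$ meets $B_1$. So assume that $\iota=\iota_{e_N,s}$ with $|s|\le2$.

Replace $f$ by $\iota$ outside $\mathsf S$, and let $D$ be the unit ball of $\mathbb R^n$. Every triple in $D\times\mathbb R$ with $\tau_f\ne0$ now lies in $\{|y_N-s|\le3\}$, hence in $B_6$. Therefore $Z(f;D\times\mathbb R)\le CZ$. For $y'\in D$ put
$$v(y')=s+\int(f-\iota)\,dy_N,\qquad\mathsf m(y')=\int|f-\chi_{\{y_N<v\}}|\,|y_N-v|\,dy_N .$$
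With the subscripts $0,\pm$ denoting values at $y'$ and $y'\pm z'$, we have
$$\iint\tau_f\,dy_N\,dz_N=\tfrac14(v_++v_--2v_0)^2+2\mathsf m_0+\tfrac12(\mathsf m_++\mathsf m_-).\tag{A.2}$$
Indeed, if the three slices are half-lines, the left side is the area of a triangle, and it equals the first term. In general, replace the slices by half-lines one at a time, using that $\tau_f$ is affine in each of them. Each difference has mean zero and first moment $\mathsf m$. For the middle slice it is integrated against
$$\int(1-f_+-f_-)\,dz_N=2y_N-v_+-v_-.$$
For an outer slice it is integrated against an affine function of slope $\frac12$. This proves (A.2).

The average over $p'\in D$ of $v(p)+v(p')-2v(\frac{p+p'}2)$ is $v(p)$ plus a compact operator on $L^2(D)$ applied to $v$. This second difference vanishes identically only for affine $v$. The usual compactness argument and (A.2) therefore give an affine function $l$ with $\|v-l\|^2_{L^2(D)}\le CZ$.

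Moreover, $(\int|f-\chi_{\{y_N<v\}}|dy_N)^2\le4\mathsf m$. So the original $f$ is within $C\sqrt Z$ of $\chi_{\{y_N<l\}}$ in $L^1(B_1)$. This contradiction proves (A.1).

*Step 4. We prove (iii).* We may assume that $e=e(f)$ is small. Write $\|\cdot\|_r=r^{-N}\|\cdot\|_{L^1(B_r)}$. For $r\ge1$ we have $Z(f;B_{8r})\le Cr^{2N+6}e$. So (A.1) gives $\iota_r\in\mathcal I$ with
$$\|f-\iota_r\|_r\le Cr^3\sqrt e .$$
Fix $r_1\ge4$ with $\int_{|y|>r_1}G<0.1$. Then $G*\iota_{r_1}(0)\in(0.1,0.9)$, so $\iota_{r_1}=\iota_{\nu,s}$ with $|s|\le1$.

If the boundary of $\iota'\in\mathcal I$ meets $B_{r/2}$, then $\|\iota'-\iota''\|_R\le C\|\iota'-\iota''\|_r$ for all $\iota''\in\mathcal I$ and $R\ge r$. This follows by comparing normals and offsets. Apply it to consecutive radii $r=2^jr_1$. By induction, as long as $r^3\sqrt e$ is small, the boundary of $\iota_r$ meets $B_{r/2}$ and $\|\iota_r-\iota_{\nu,s}\|_r\le Cr^3\sqrt e$.

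Hence $\|f-\iota_{\nu,s}\|_r\le Cr^3\sqrt e$ for these radii. For larger radii this bound is trivial. Since $G\le C|y|^{-N-5}$, summation over dyadic annuli gives (iii). ∎

## Appendix B. Proof of Lemma 3.6

The claim for $J_F$ follows in tubular coordinates. The claim for $P_\varepsilon$ follows from $\varepsilon^{-1}\omega(\varepsilon z)\to\int_{\partial\Omega_0}|z\cdot\nu|$ and $\omega(z)\le C|z|$.

For $B_\varepsilon$, let $\sigma$ be the signed distance to $\partial\Omega_0$, and fix a small $r_0>0$. Triples with $\varepsilon|z|>r_0$ contribute $O(\varepsilon^2)$. For any other triple with $\tau\ne0$, the restriction of $\sigma$ to the segment has both a zero and a critical point. So we can write
$$x=y+\varepsilon^2a\,\nu(y),\qquad z=z'+\varepsilon b\,\nu(y),\qquad y\in\partial\Omega_0,\quad z'\perp\nu(y),$$
with $|a|+|b|\le C|z|^2\le4C|z'|^2$. In these variables, $\sigma(x)=\varepsilon^2a$ and
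$$\sigma(x\pm\varepsilon z)=\varepsilon^2\big(a\pm b-\tfrac12A(z',z')+o(1)\big).$$
Thus $\tau$ tends a.e. to the indicator of a triangle of area $\frac14A(z',z')^2$ in the $(a,b)$-plane. The Jacobian, divided by $\varepsilon^3$, is bounded and tends to $1$. Also $G(z)\le G(z')$, and $|z'|^4G(z')$ is integrable on $\nu^\perp$. Dominated convergence and (2.1) give $B_\varepsilon\to\int_{\partial\Omega_0}Q(A)\,d\mathcal H^n$. ∎
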